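\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\bFil}{\overline{\mathrm{Fil}}{}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
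\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A Gross--Zagier formula for $GL_{2n}$ via Eisenstein cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\geq 2$, and let $\tau$ be a level one cuspidal representation of $GL_{2n}$ over $\Q$, of symplectic type and mildly regular cohomological weight, whose $L$-function vanishes at the center. The Eisenstein series on $Sp_{4n}$ induced from $\tau$ then has no residue, and we use it as a Green form on a Kuga variety over $\mc{A}_{2n}$. We prove that its integral over an explicit cycle, supported on the locus of products $\mc{A}_n\times\mc{A}_n$, is a nonzero multiple of $L'(1/2,\tau)$. We also prove that this integral depends only on the rational equivalence class of the cycle.

Consequently, a simple central zero gives rise to a homologically trivial cycle of infinite order, defined over $\Q$, as the Beilinson--Bloch conjecture predicts. The result covers all odd symmetric powers, from the third on, of all level one cuspidal eigenforms.
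\end{abstract}

\section*{Introduction}

Let $\tau$ be a cuspidal automorphic representation of $GL_{2n}(\A)$ of symplectic type. The Eisenstein series on $Sp_{4n}$ induced from $\tau$ have a pole at $s=1/2$ exactly when $L(1/2,\tau)\ne 0$. When $n=1$ and the pole is present, the fate of the residual cohomology classes is described by a theorem of Mundy \cite{mundy}. This paper is about what happens, for larger $n$, when the pole is absent. The conjecture of Beilinson and Bloch then predicts an algebraic cycle of infinite order, and our aim is to produce one when the zero is simple. We start by describing the objects involved.

We assume throughout that $n\geq 2$, and that
\begin{equation}
\label{A1}
\tau\textrm{ has trivial central character, and }L(s,\tau,\textstyle\bigwedge^2)\textrm{ has a pole at }s=1;\tag{A.1}
\end{equation}
\begin{equation}
\label{A2}
\tau\textrm{ is unramified at every finite place.}\tag{A.2}
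\end{equation}
We assume next that the infinitesimal character of $\tau_\infty$ is $\{\pm w_1/2,\dotsc,\pm w_n/2\}$, where
\begin{equation}
\label{A3}
\textrm{the }w_i\textrm{ are odd integers with }w_i-w_{i+1}\geq 4\textrm{ and }w_n\geq 3.\tag{A.3}
\end{equation}
Finally, we assume that
\begin{equation}
\label{A4}
L(1/2,\tau)=0.\tag{A.4}
\end{equation}

Put $g=2n$ and fix an integer $r\geq (w_1+1)/2-2n$. Let $\mc{A}_n$ be the moduli stack over $\Q$ of principally polarized abelian varieties of dimension $n$, and let $\X_n$ be the $r$-fold fiber power of the universal abelian scheme over it. Write $\X=\X_g$ and $\Y=\X_n\times\mc{A}_n$. There is a finite morphism
\[\iota:\Y\to\X,\qquad ((A_1,x_1,\dotsc,x_r),A_2)\mapsto(A_1\times A_2,(x_1,0),\dotsc,(x_r,0)).\]
The codimension and the dimension of its image are, respectively,
\[b=n^2+nr\qquad\textrm{and}\qquad c=b+n.\]
Let $\lambda$ be the first Chern class of the Hodge bundle of $A_1$. Our cycle is
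\[\mc{Z}=\iota_*(\lambda\cap[\Y])\in\CH^{b+1}(\X).\]

Let $\T$ be the classical Hecke algebra of $Sp_{2g}(\Z)$ with rational coefficients. It acts on the Chow groups and the cohomology of $\X$ through isogenies. Let $\tau_{p,1},\dotsc,\tau_{p,g}$ be the Satake parameters of $\tau_p$, and let $\chi:\T\to\C$ be the character with Satake parameters
\[(x_0;x_1,\dotsc,x_g)=(p^c;\,p^{-1/2}\tau_{p,1},\dotsc,p^{-1/2}\tau_{p,g}),\]
normalized so that $\chi(T(p))=x_0\prod_i(1+x_i)$. Let $\mf{m}$ be the kernel of $\chi$.

\begin{introthm}
\label{thmA}
Assume \eqref{A1}--\eqref{A4}.
\begin{enumerate}[label=(\alph*)]
\item The class of $\mc{Z}$ in the localization $H^{2b+2}(\X(\C),\Q)_{\mf{m}}$ is zero.
\item If $L'(1/2,\tau)\ne 0$, then the class of $\mc{Z}$ in the localization $\CH^{b+1}(\X)_{\mf{m}}$ is nonzero.
\end{enumerate}
In particular, if $L(s,\tau)$ has a simple zero at $s=1/2$, then for some $T\in\T$ the cycle $T\mc{Z}$ is homologically trivial and of infinite order.
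\end{introthm}

The character $\chi$ belongs to the Arthur parameter $\tau[2]\boxplus 1$. When the root number of $\tau$ is $-1$, the contribution of this parameter to $H^{2b+1}(\X_{\overline{\Q}},\overline{\Q}_\ell)$ consists of copies of the $2n$-dimensional Galois representation attached to $\tau$. This follows from Arthur's classification and Ta\"ibi's description of intersection cohomology, recalled in \cite{CPT}. So Theorem \ref{thmA} is the existence statement in the Beilinson--Bloch conjecture for $\tau$ in analytic rank one. We do not use this description in any proof.

Let us comment on the hypotheses. Assumption \eqref{A3} says that the Eisenstein series at $s=1/2$ has the infinitesimal character of a finite dimensional representation. The condition $n\geq 2$ is necessary, since $\lambda$ is torsion on $\mc{A}_1$. Assumption \eqref{A2} is a real limitation of the proof, which needs smooth integral models at all primes. We make no claim for ramified $\tau$, and none about upper bounds for the Chow group or about Abel--Jacobi images.

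Theorem \ref{thmA} (b) follows from two statements about a single differential form. In Section \ref{subsecgreen} we construct an Eisenstein series $\E$ which is a $dd^c$-closed form of type $(c-1,c-1)$ on $\X(\C)$, and which is a Hecke eigenform with character $\chi$. Say that a cycle on $\X$ \textit{avoids the cusp} if the Zariski closure of its image in the Satake compactification of $\mc{A}_g$ over $\Z$ is disjoint from the zero dimensional cusp, in every characteristic. The form $\E$ is integrable over such cycles, and $\mc{Z}$ has a representative of this kind.

\begin{introthm}
\label{thmB}
For the representative of $\mc{Z}$ constructed in Section \ref{subsecformula}, we have
\[\int_{\mc{Z}}\E=C_\infty\cdot L'(1/2,\tau),\]
where $C_\infty$ is a nonzero archimedean Friedberg--Jacquet integral.
\end{introthm}

\begin{introthm}
\label{thmC}
Let $W$ be a cycle of codimension $b+1$ on $\X$, defined over $\Q$, which avoids the cusp. If $W$ is rationally equivalent to zero on $\X$, then $\int_W\E=0$.
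\end{introthm}

One should think of $\E$ as a Green form for a homologically trivial combination $B$ of $b$-dimensional toric strata in the boundary of $\X$, and of $\int_W\E$ as the height pairing of $B$ with $W$. Then Theorem \ref{thmB} is a formula of Gross--Zagier type. Note that $B$ cannot be paired with itself, because a cycle to be paired with $B$ must have dimension $c-1=b+n-1$. This is why $\mc{Z}$ is needed.

The derivative arises as follows. Stokes' theorem moves the integral of $\E$ to the cusp of $\Y$, where it becomes the period of a cusp form in $\tau$ over $GL_n\times GL_n$. The Petersson metric on $\lambda$ inserts the factor $\log\vert\det h_1/\det h_2\vert$ into this period, and so it differentiates the Friedberg--Jacquet integral. For Theorem \ref{thmC}, we replace the constant term of $\E$ by a compactly supported form and push it into the cusp, where it converges to $B$. The product formula then shows that the resulting number lies in $\Q\log 3$, and also in $\Q\log 2$.

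\subsection*{Previous results}

The model for Theorem \ref{thmB} is the formula of Gross and Zagier \cite{GZ}, extended to higher weight by Zhang \cite{zhang}. In higher rank, Li and Liu \cite{LL} proved a statement of the shape of Theorem \ref{thmA} for unitary Shimura varieties, with trivial coefficients, under local hypotheses and over totally real fields other than $\Q$. Liu \cite{liu} has recently conjectured a version for general balanced weights, and proved a Gross--Zagier formula for them in two variables. These works all use an auxiliary CM field. For our $\tau$, the base change to any imaginary quadratic field has root number $(-1)^n$, so for even $n$ it never has a simple central zero. We do not know an earlier result like Theorem \ref{thmA} for the symmetric cube.

The idea that a vanishing central value should give a mixed motive in Eisenstein cohomology, whose height is the central derivative, is due to Harder \cite{harder}. He sketched the computation for $Sp_4$, which is the case $n=1$ excluded here. Bajpai and Cavicchi \cite{BC} took up this program for Picard surfaces, and Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt \cite{CKPPPS} identified Harder's class in one case with a combination of boundary strata of $\overline{\mc{M}}_{2,14}$. Our starting point was Mundy's construction \cite{mundy} of explicit primitives out of regular Eisenstein series. He relates it to a method of Skinner for producing the extensions predicted by Beilinson, Bloch and Kato. The form $\E$ is a primitive of this kind, for a parabolic whose Levi factor has no discrete series.

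The unfolding in Lemma \ref{lemperiod} is that of Ginzburg, Rallis and Soudry \cite{GRS}, following Jacquet and Rallis \cite{JR}. The cohomological reading of the Friedberg--Jacquet integral \cite{FJ} goes back to Ash and Ginzburg \cite{AG}, and the archimedean nonvanishing that we need is Sun's \cite{sun}. Lemma \ref{lemhodge} is an elementary case of the Hodge theory at the boundary developed by Harris and Zucker \cite{HZ}. The choice of $\mc{Z}$ was suggested by the function field formalism of Liu and Wang \cite{LW}.

\subsection*{Notation and conventions}

All $L$-functions are unitarily normalized and have no archimedean factor. Cycles and Chow groups have rational coefficients unless we say otherwise. Integrals over stacks are orbifold integrals. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

We write $G=Sp_{2g}$ and $\Gamma=G(\Z)$. We write $P=MN$ for the Siegel parabolic, with $M=GL_g$, and we put $\Gamma_P=\Gamma\cap P(\R)$. The subgroup $Sp_{2n}\times Sp_{2n}$ of $G$ is called $H$, and $P\cap H=M_HN_H$, with $M_H=GL_n\times GL_n$. Fraktur letters denote complexified Lie algebras.

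\tableofcontents

\section{The $SL_2$ case}

We first illustrate the proof of Theorem \ref{thmC} on a curve, where it is a classical computation. Nothing in this section is used later.

Let $X$ be the compactified modular curve of full level $m\in\{3,4\}$ over $\Q(\zeta_m)$. Let $B=\sum a_\kappa\kappa$ be a divisor of degree zero supported on the cusps. Since the degree is zero, the corresponding combination of weight zero Eisenstein series has no residue. Its value is a harmonic function $\E$, of the form $a_\kappa\log\vert q\vert^2+a_\kappa'+O(\vert q\vert)$ near $\kappa$.

Let $\eta_t$ be obtained from $\E$ by subtracting these constant terms above height $t$, with a smooth cutoff. Then $dd^c\eta_t$ has compact support, and it converges to the current $\delta_B$ as $t\to\infty$. So if $W=\dv f$ misses the cusps, then
\[\int_W\E=\lim_{t\to\infty}\int_W\eta_t=\lim_{t\to\infty}\int_X\log\vert f\vert^2\,dd^c\eta_t=\log\Bigl\vert\prod_\kappa f(\kappa)^{a_\kappa}\Bigr\vert^2.\]
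Suppose that $f$ is defined over $\Q(\zeta_m)$ and that $W$ misses the cusps in every characteristic prime to $m$. At a prime $\mf{p}\nmid m$, the valuation of $f(\kappa)$ is the multiplicity of the special fiber in the divisor of $f$, which does not depend on $\kappa$. As $B$ has degree zero, the product above is a unit away from $m$. Hence $\int_W\E\in\Q\log m$.

Two new things happen in higher rank. The constant term no longer has compact support along the cusp, and a rational equivalence on the open variety may leave a remainder in the boundary. We deal with the first by Hodge theory and with the second by Hecke operators.

\section{Results at the archimedean place}

This section constructs the form $\phi_0$ from which $\E$ will be induced. The main result is Proposition \ref{propphi}.

\subsection{Setup: The cusp}

Let $\mc{D}=\mf{H}_g\times M_{g,r}(\C)$, with coordinates $Z=X+iY$ and $z=u-Zv$, where $u$ and $v$ are real. The group $GSp_{2g}(\R)^+\ltimes M_{2g,r}(\R)$ acts holomorphically on $\mc{D}$, in the usual way on $Z$ and affinely on $\binom{u}{v}$. The quotient by $\Gamma\ltimes M_{2g,r}(\Z)$ is $\X(\C)$.

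Let $\X_P$ be the quotient of $\mc{D}$ by $\Gamma_P\ltimes M_{2g,r}(\Z)$. This group equals $\Lambda\rtimes\Gamma'$, where $\Lambda=\Sym_g(\Z)\oplus M_{g,r}(\Z)$ acts by real translations of $(Z,z)$, and $\Gamma'=GL_g(\Z)\ltimes M_{g,r}(\Z)$ acts linearly. We write $(Z,z)=x+iy$, where $x\in\Lambda_\R$ and $y$ lies in the cone $C\subset\Lambda_\R$ defined by $Y>0$. Thus $\X_P$ is a bundle of compact tori over $\Gamma'\backslash C$.

Let $\min Y$ be the least value of the quadratic form $Y$ on $\Z^g\setminus\{0\}$, and put
\[U_R=\{\min Y>R\}\subset\X_P.\]
The inclusion is a homotopy equivalence. For large $R$ the sets $U_R$ embed in $\X(\C)$, as the preimages of a fundamental system of neighborhoods of the cusp. We always take $R$ this large.

A form on $\X_P$ is \textit{invariant} if it is invariant under $\Lambda_\R$. It is then a sum of terms $a(y)\,dx_I\wedge dy_J$, and we call $\vert I\vert$ the \textit{weight} of such a term. The differential preserves the weight. Invariant forms compute the cohomology of $\X_P$, with or without compact supports, so this cohomology is graded by weight.

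For $t>0$ let $[t](Z,z)=(tZ,tz)$. The operator $[t]^*$ acts on invariant forms, and it acts as $t^j$ on cohomology of weight $j$. When $t$ is an integer, $[t]$ is a finite covering of $\X_P$, so the weight grading is defined over $\Q$. For an invariant form $\omega$ we put
\[\omega_t=t^c[t^{-1}]^*\omega.\]

Call a complex of invariant forms \textit{stable} if it is preserved by the projections to each weight and to each Hodge type, and by contraction with $\vartheta=\sum y_j\,\partial/\partial x_j$. Write $\Fil^p$ for the Hodge filtration and $\bFil^p$ for its conjugate.

\begin{lemma}
\label{lemhodge}
Let $\Omega$ be a stable complex, or a quotient of one by another.
\begin{enumerate}[label=(\alph*)]
\item The maps from $H^*(\Fil^p\Omega)$ and $H^*(\bFil^p\Omega)$ to $H^*(\Omega)$ are injective, and both images equal the part of weight at least $p$.
\item A class of degree $2c$ and weight $c$ is represented by a closed form of type $(c,c)$.
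\item A class of degree $2c-1$ and weight $c$ is represented by $\partial\phi$ for some $\phi$ of type $(c-1,c-1)$.
\item If $H^{2c-1}(\Omega)=H^{2c}(\Omega)=0$, then every closed form of type $(c,c)$ is $dd^c$ of a form of type $(c-1,c-1)$.
\item If $H^{2c-2}(\Omega)=H^{2c-1}(\Omega)=0$, then every $dd^c$-closed form of type $(c-1,c-1)$ equals $\partial a+\bar\partial a'$ for some $a$ and $a'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lie derivative $\mc{L}_\vartheta$ is null homotopic on $\Omega$. It is the nilpotent derivation which kills functions and the $dy_j$, and sends $dx_j$ to $dy_j$. So $\exp(\pm i\mc{L}_\vartheta)$ is an automorphism of $\Omega$ which is the identity on cohomology and replaces $dx_j$ by $dx_j\pm i\,dy_j$. It carries the forms of weight at least $p$, which are a direct summand of the complex, onto $\Fil^p$ or $\bFil^p$. This proves (a).

For (b), take representatives $\omega\in\Fil^c$ and $\omega'\in\bFil^c$. In degree $2c-1$ we have $\Omega=\Fil^c\oplus\bFil^c$, so $\omega-\omega'=d\kappa+d\kappa'$ with $\kappa\in\Fil^c$ and $\kappa'\in\bFil^c$. Then $\omega-d\kappa=\omega'+d\kappa'$ has type $(c,c)$.

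Suppose now that $\omega\in\Fil^c$ and $\omega'\in\bFil^c$ have degree $2c-1$, and that $\omega-\omega'=d\kappa$. Comparing types gives $\omega\in\partial\phi+d\,\Fil^c$, where $\phi$ is the $(c-1,c-1)$-component of $\kappa$. Applied to two representatives of one class, this proves (c). For (d), use (a) to write the given form both as $d\omega$ and as $d\omega'$. Then $\omega-\omega'$ is exact, and so $d\omega=\bar\partial\partial\phi$.

Finally let $\phi$ be as in (e). By (a), we have $\partial\phi=d\omega$ and $\bar\partial\phi=d\omega'$ with $\omega\in\Fil^c$ and $\omega'\in\bFil^c$. Then $\phi-\omega-\omega'$ is closed, hence exact, and we take its $(c-1,c-1)$-component.
\end{proof}

\subsection{Setup: Coefficients}

Put $\mu_i=(w_i+1)/2-(2n+2-2i)$. By \eqref{A3}, the weight $\mu=(\mu_1,\mu_1,\dotsc,\mu_n,\mu_n)$ of $G$ is dominant, and we have $r\geq\mu_1$. With $\rho=(g,\dotsc,1)$, the entries of $\mu+\rho$ are the numbers $(w_i\pm 1)/2$.

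The constant forms in $(u,v)$ make up a representation of $G$ which contains $(\bigwedge^g(\C^{2g})^\vee)^{\otimes r}$. Let $\psi$ be the symplectic form. For $0\leq i\leq n$, the vector
\[f_i=e_1^\vee\wedge\dotsb\wedge e_{2i}^\vee\wedge\psi^{n-i}\in\textstyle\bigwedge^g(\C^{2g})^\vee\]
is a highest weight vector of weight $(1^{2i},0^{g-2i})$, where the $e_j^\vee$ span the appropriate isotropic flag. As $r\geq\mu_1$, some product $f_{i_1}\otimes\dotsb\otimes f_{i_r}$ has weight $\mu$. Let $V$ be the irreducible representation that it generates. Integration over the fiber $A_1^r$ of $\Y$ gives an $H$-invariant functional $\ell:V\to\C$.

\begin{lemma}
\label{lemell}
The functional $\ell$ is nonzero.
\end{lemma}

\begin{proof}
It is evaluation at $\xi^{\otimes r}$, where $\xi$ is the Pl\"ucker vector of a nondegenerate $g$-dimensional subspace of $\C^{2g}$. The orbit of this subspace is open in the Grassmannian. Hence none of the functions $h\mapsto f_i(h\xi)$ on $G(\C)$ vanishes identically, and so no product of them does.
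\end{proof}

A form on $\mc{D}$ is \textit{$V$-valued} if it is a sum of products of forms on $\mf{H}_g$ with elements of $V$. Its \textit{coefficients} are the functions on $G(\R)$ obtained by pulling it back by $h\in G(\R)$ and evaluating on tangent vectors at $(i1_g,0)$.

Let $\mc{F}$ be a space of smooth functions on $GL_g(\Z)\backslash GL_g(\R)$ which is stable under $\mf{gl}_g$ and $O(g)$. Let $\Omega(\mc{F})$ be the complex of invariant $V$-valued forms on $\X_P$ whose coefficients, restricted to $M(\R)$, lie in $\mc{F}$. This complex is stable. Indeed, the operations in question are pointwise and commute with $P(\R)$. They preserve $V$-valued forms, because the weight and the Hodge type of a constant form are given by cocharacters of $GSp_{2g}$, and because $\vartheta$ does not move $u$ or $v$. Splitting the complex $C^*(\mf{n},V)$ as an $M$-module gives
\begin{equation}
\label{eqnkostant}
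H^j(\Omega(\mc{F}))=\bigoplus_q H^{j-q-gr}\bigl(\mf{gl}_g,O(g);\mc{F}\otimes H^q(\mf{n},V)\bigr).
\end{equation}

We use the following spaces $\mc{F}$. Let $\tau_s$ consist of the functions $\varphi(h)\vert\det h\vert^{n+1/2+s}$, where $\varphi$ is a level one automorphic form in $\tau$. Let $\tau_s[\log]$ be obtained from $\tau_s$ by allowing polynomials in $\log\vert\det h\vert$ as factors. Let $\mc{F}_0$ and $\mc{F}_1$ be the tensor products of $C_c^\infty(\R_{>0})$, in the variable $\vert\det h\vert$, with a space of functions on $GL_g(\Z)\backslash\{\det h=\pm 1\}$. For $\mc{F}_0$ this is the space of smooth functions with compact support. For $\mc{F}_1$ it is the space of functions that decrease rapidly with all their derivatives.

A theorem of Borel \cite[Theorem 5.2]{borel} says that, for an arithmetic quotient and any finite dimensional coefficient system, the compactly supported forms and the rapidly decreasing forms have the same cohomology. By \eqref{eqnkostant}, it follows that
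\begin{equation}
\label{eqnborel}
\Omega(\mc{F}_1)/\Omega(\mc{F}_0)\textrm{ is acyclic.}
\end{equation}

\subsection{$(\mf{g},K)$-cohomology}

By \eqref{A3} and \cite[Lemme 3.14]{clozel}, the representation $\tau_\infty$ is tempered and cohomological, and its $(\mf{sl}_g,SO(g))$-cohomology lies in the degrees from $n^2$ to $n^2+n-1$. Write its infinitesimal character as $a_1>\dotsb>a_g$. Then $a_{g+1-i}=-a_i$, and consecutive entries differ by at least $2$.

By Kostant's theorem \cite{kostant}, the constituents of $H^q(\mf{n},V)$ have highest weights $w(\mu+\rho)-\rho$, for certain Weyl elements $w$ of length $q$. The one attached to $w$ contributes to \eqref{eqnkostant}, for $\mc{F}=\tau_s$ or $\tau_s[\log]$, only if
\[w(\mu+\rho)=(a_1-s,\dotsc,a_g-s).\]
The length of $w$ is the number of pairs $i\leq j$ with $a_i+a_j<2s$. For $s=1/2$ these are the pairs with $i+j\geq g+1$, and there are $n^2+n$ of them. We call the corresponding constituent $V^+$. For $s=-1/2$ they are the pairs with $i+j\geq g+2$, and there are $n^2$ of them.

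\begin{lemma}
\label{lemcoh}
\begin{enumerate}[label=(\alph*)]
\item Every $\phi\in\Omega(\tau_{1/2})$ satisfies $\phi_t=\phi$, and the cohomology of $\Omega(\tau_{1/2})$ has weight $c$.
\item We have $H^j(\Omega(\tau_{-1/2}[\log]))=0$ for $j\geq 2c-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $[t]$ is the product of the scalar $t^{1/2}\in GSp_{2g}(\R)$, which acts on $V$ by $t^{nr}$, and of $t^{1/2}1_g\in M(\R)$, which acts on $\tau_{1/2}$ by $t^{n(n+1)}$. So $[t]^*=t^c$ on $\Omega(\tau_{1/2})$. The infinitesimal generator of $[t]^*$ is the sum of the weight and the Lie derivative along $\sum y_j\,\partial/\partial y_j$, and the latter is null homotopic. This proves (a).

The polynomial ring in $\log\vert\det h\vert$ has no higher cohomology for the center of $\mf{gl}_g$. So the cohomology in (b) lies in degrees at most $gr+n^2+(n^2+n-1)=2b+n-1$. This is less than $2c-2=2b+2n-2$, because $n\geq 2$.
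\end{proof}

\subsection{The modular symbol}

Let $\Y_P$ be the analogue of $\X_P$ for $\Y$. It maps to $\X_P$, with $Y=\diag(Y_1,Y_2)$. Let $\Sigma\subset\Y_P$ be the hypersurface $\det Y=1$, and put
\[\upsilon=\tfrac{1}{2}\log(\det Y_1/\det Y_2).\]
In terms of $(h_1,h_2)\in M_H(\R)$, this is $\log\vert\det h_1/\det h_2\vert$.

Let $\omega\in\Omega(\tau_{1/2})$ have degree $2c-1=\dim_\R\Sigma$. After integration along the compact fibers, its restriction to $\Sigma$ is $\varphi_\omega(h_1,h_2)$ times an invariant measure, for a coefficient $\varphi_\omega\in\tau$. By \eqref{A1}, the representation $\tau$ has a Shalika model \cite{JS90}. The theorem of Friedberg and Jacquet \cite{FJ} therefore gives
\begin{equation}
\label{eqnFJ}
\int_\Sigma e^{(s-1/2)\upsilon}\,\omega=L(s,\tau)\,\mc{P}_\infty(s,\varphi_\omega).
\end{equation}
The same formula holds for the period of any level one form in $\tau$. The archimedean integral $\mc{P}_\infty(s,\cdot)$ is holomorphic at $s=1/2$, and $\mc{P}_\infty(1/2,\cdot)$ is a nonzero continuous $M_H(\R)$-invariant functional on $\tau_\infty$; see also \cite[Section 3]{GR}. In particular, \eqref{A4} implies that the period over $M_H$ of every level one form in $\tau$ is zero.

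\begin{proposition}
\label{propphi}
There is a form $\phi_0\in\Omega(\tau_{1/2})$ of type $(c-1,c-1)$ such that $dd^c\phi_0=0$, and such that the closed form $\varepsilon=\frac{1}{2\pi i}\partial\phi_0$ satisfies $\mc{P}_\infty(1/2,\varphi_\varepsilon)\ne 0$.
\end{proposition}

\begin{proof}
\textit{Step 1.} We show that the map
\[\ell^+:V^+\subset H^{n^2+n}(\mf{n},V)\to H^{n^2+n}(\mf{n}_H,\C),\]
given by restriction and by $\ell$, is nonzero. The group $H$ is the centralizer of an involution $\jmath\in M$. Choose a basis $e_1,\dotsc,e_g$ of $\C^g$ in which $\jmath$ exchanges $e_i$ and $e_{g+1-i}$. Then $\mf{n}=\Sym^2\C^g$, and $\mf{n}_H$ is the fixed space of $\jmath$. Kostant's highest weight vector of $V^+$ is
\[\bigwedge_{i\leq j,\ i+j\geq g+1}(e_ie_j)^\vee\otimes v_{w\mu},\qquad w\mu=(\mu_1,\dotsc,\mu_n,-\mu_n,\dotsc,-\mu_1),\]
where $v_{w\mu}\in V$ is an extremal weight vector. The monomials $e_ie_j$ that occur here represent the orbits of $\jmath$ on all monomials, each exactly once. So the wedge product restricts to a nonzero top form on $\mf{n}_H$.

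The line $\C v_{w\mu}$ is stable under the parabolic subalgebra $\mf{q}$ attached to the cocharacter $(n,\dotsc,1,-1,\dotsc,-n)$. Since $\jmath$ inverts this cocharacter, we have $\mf{h}+\mf{q}=\mf{g}$. Thus $v_{w\mu}$ generates $V$ under $\mf{h}$, and $\ell(v_{w\mu})\ne 0$ by Lemma \ref{lemell}.

\textit{Step 2.} The map $\omega\mapsto\mc{P}_\infty(1/2,\varphi_\omega)$ is restriction of cochains to $M_H$, followed by invariant functionals. So it kills exact forms. On the summand of \eqref{eqnkostant} belonging to $V^+$, it comes from the archimedean modular symbol
\[H^{n^2+n-1}(\mf{sl}_g,SO(g);\tau_\infty\otimes V^+)\to\C\]
built from $\mc{P}_\infty(1/2,\cdot)$ and $\ell^+$. Sun's theorem \cite[Theorem 5.1]{sun} says that this symbol is nonzero whenever both functionals are nonzero; see also \cite[Theorem 3.11]{JST}.

The symbol is invariant under $O(n)\times O(n)$, because this group preserves the orientation of $\Sigma$. As $O(n)\times O(n)$ meets both components of $O(g)$, the symbol is nonzero on an $O(g)$-invariant class. The center of $\mf{gl}_g$ acts trivially on $\tau_{1/2}\otimes V^+$. So we obtain a class in the cohomology of $\Omega(\tau_{1/2})$, of degree
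\[gr+(n^2+n)+(n^2+n-1)=2c-1,\]
on which the symbol is nonzero. It has weight $c$ by Lemma \ref{lemcoh} (a). By Lemma \ref{lemhodge} (c), it is represented by a form $\frac{1}{2\pi i}\partial\phi_0$. This form is closed, which means that $dd^c\phi_0=0$.
\end{proof}

\section{Siegel Eisenstein series}

\subsection{Preliminaries on growth}

We measure forms with a metric on $\mc{D}$ which is invariant under $G(\R)\ltimes M_{2g,r}(\R)$. For a form $\omega$ on $\X_P$, put
\[\Theta\omega=\sum_{\gamma\in\Gamma_P\backslash\Gamma}\gamma^*\omega.\]

Let $\Vert Y\Vert=\max(1,\det Y,1/\min Y)$. For $x\in\X(\C)$, let $\Vert x\Vert$ be the infimum of $\Vert Y\Vert$ over the lifts of $x$. On a Siegel set, $\Vert x\Vert$ and $1+\tr Y$ are bounded by powers of each other. The classical series $\sum_\gamma\det(\im\gamma Z)^{g+1}$ converges and has moderate growth, and $\det Y\gg\Vert Y\Vert^{-g}$. Hence for every $A$ there is an $A'$ such that
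\begin{equation}
\label{eqnsum}
\sum_{\gamma\in\Gamma_P\backslash\Gamma}\Vert\im\gamma Z\Vert^{-A'}\ll\Vert x\Vert^{-A}.
\end{equation}

Call a $V$-valued form on $\X(\C)$ \textit{Schwartz} if all derivatives of its coefficients are $O(\Vert x\Vert^{-A})$ for every $A$. By \eqref{eqnsum}, the map $\Theta$ carries $\Omega(\mc{F}_1)$ to Schwartz forms.

\begin{lemma}
\label{lemtempered}
Let $W$ be an irreducible closed subvariety of $\X_\C$, and let $f$ be a nonzero rational function on $W$. Then $(1+\vert\log\vert f\vert\vert)\Vert x\Vert^{-A}$ is integrable on $W$ for large $A$. For a Schwartz form $\eta$, we have
\[\int_W\log\vert f\vert^2\,dd^c\eta=\int_{\dv f}\eta.\]
The same holds for the Petersson norm of a Siegel modular form in place of $\vert f\vert$, with the usual curvature term.
\end{lemma}

\begin{proof}
This is the standard estimate of \cite{mumford}. Cover a smooth toroidal compactification of a finite cover of $\X$ by finitely many charts coming from $\mc{D}$, with boundary $q_1\dotsb q_l=0$. In such a chart, $Y$ is bounded below, $v$ is bounded, and $\tr Y$ is comparable to $1+\sum_{j\leq l}\vert\log\vert q_j\vert\vert$. The entries of $dZ$ and $dz$ have at most logarithmic poles. So the invariant metric is bounded by a power of $\Vert x\Vert$ times
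\[\sum_{j\leq l}\vert dq_j/q_j\vert^2+\sum_{j>l}\vert dq_j\vert^2.\]
Pass to a resolution of the closure of $W$ on which the boundary and $\dv f$ have normal crossings. The integrability then reduces to that of $\vert\log\vert q\vert\vert^{-2}\vert dq/q\vert^2$ and of $\vert\log\vert q\vert\vert\,\vert dq\vert^2$ near $q=0$.

The Poincar\'e--Lelong formula holds for compactly supported $\eta$, and it extends to Schwartz forms by density. A modular form is holomorphic in these charts, and $\log\det Y$ has moderate growth, so the last assertion is proved in the same way.
\end{proof}

Call a family of forms on $\X_P$, indexed by $t\geq 1$, \textit{receding} if it has the following two properties. The $t$th form is supported where $\det Y\gg t^g$. For some $a$ and every $A$, it is
\[O\bigl((\det Y)^a(\min Y/\det Y^{1/g})^A\bigr),\]
uniformly in $t$. For example, $(\omega_t)$ is receding if $\omega\in\Omega(\mc{F}_1)$.

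On the set $\min Y\leq R$, a receding family is $O(t^{-A}\Vert Y\Vert^{-A})$ for every $A$. Combining this with \eqref{eqnsum} and Lemma \ref{lemtempered}, we obtain the following.

\begin{lemma}
\label{lemreceding}
Let $\omega^{(t)}$ be a receding family. The sum of those terms of $\Theta\omega^{(t)}$ for which $\min(\im\gamma Z)\leq R$ is $O(t^{-A}\Vert x\Vert^{-A})$ for every $A$. In particular, if a cycle $W$ misses $U_R$, then $\int_W\Theta\omega^{(t)}$ converges absolutely and tends to $0$ as $t\to\infty$.\qed
\end{lemma}

\subsection{The Green form}
\label{subsecgreen}

Let $\phi_s$ be a level one flat section of the normalized induction of $\tau\vert\det\vert^s$ from $P$, and let $E(\phi,s)$ be its Eisenstein series. Its constant terms along the proper standard parabolics other than $P$ vanish. Along $P$ its constant term is $\phi_s+M(s)\phi_s$, where
\[M(s)=\frac{L(s,\tau)\,L(2s,\tau,\bigwedge^2)}{L(s+1,\tau)\,L(2s+1,\tau,\bigwedge^2)}\,M_\infty(s);\]
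see \cite[Section 6.3]{shahidi}. At $s=1/2$, the denominator is an absolutely convergent Euler product, and $M_\infty(s)$ is holomorphic because $\tau_\infty$ is tempered. The pole of $L(2s,\tau,\bigwedge^2)$ is simple, and it is cancelled by \eqref{A4}. So all these Eisenstein series are holomorphic at $s=1/2$, and there $\phi\mapsto E(\phi,1/2)$ is a map of $(\mf{g},K)$-modules.

We apply this map to the coefficients of the form $\phi_0$ of Proposition \ref{propphi}. The result is a $V$-valued form $\E$ on $\X(\C)$, of type $(c-1,c-1)$, with $dd^c\E=0$. Its constant term is $\phi_0+\phi_1$, where $\phi_1\in\Omega(\tau_{-1/2})$ has the same type and $dd^c\phi_1=0$. By Lemmas \ref{lemcoh} (b) and \ref{lemhodge} (e), we can write
\[\phi_1=\partial a+\bar\partial a',\qquad a,a'\in\Omega(\tau_{-1/2}[\log]),\]
with $a$ of type $(c-2,c-1)$ and $a'$ of type $(c-1,c-2)$.

Fix a smooth function $\beta$ on $\R_{>0}$ which is $0$ on $(0,1]$ and $1$ on $[2,\infty)$. Write $\beta^{(t)}=\beta(\det Y/t^g)$, and define
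\[\theta^{(t)}=\beta^{(t)}\phi_0+\partial(\beta^{(t)}a)+\bar\partial(\beta^{(t)}a'),\qquad\eta^{(t)}=\E-\Theta\theta^{(t)},\qquad\alpha=dd^c(\beta^{(1)}\phi_0).\]
The family $\theta^{(t)}$ is receding, since cusp forms decrease rapidly. The form $\alpha$ is closed and lies in $\Omega(\mc{F}_1)$. By Lemma \ref{lemcoh} (a), we have $\alpha_t=dd^c(\beta^{(t)}\phi_0)$. Therefore
\begin{equation}
\label{eqnddceta}
dd^c\eta^{(t)}=-\Theta\alpha_t.
\end{equation}

\begin{lemma}
\label{lemperiod}
The form $\eta^{(t)}$ is Schwartz. Each of its coefficients has integral zero over $H(\Z)\backslash H(\R)$.
\end{lemma}

\begin{proof}
Let $E^\varrho(\phi,s)$ be Arthur's truncation of $E(\phi,s)$ at $\det Y=\varrho$. It decreases rapidly, locally uniformly in $s$ away from the poles \cite[I.2.13]{MW}. The form $\theta^{(t)}$ equals $\phi_0+\phi_1$ for large $\det Y$, and it vanishes for small $\det Y$. So every coefficient of $\eta^{(t)}$, and every derivative of one, has the form $E^\varrho(\phi,1/2)+\Theta f$. Here $f$ is a finite sum of level one sections induced from $\tau$, each multiplied by a bounded, compactly supported function of $\det Y$. By \eqref{eqnsum}, this proves the first assertion.

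For $\re(s)$ large, $E^\varrho(\phi,s)$ is itself of the form $\Theta f$, with
\[f=1_{\det Y\leq\varrho}\,\phi_s-1_{\det Y>\varrho}\,M(s)\phi_s,\]
and $f$ is bounded by a large negative power of $\Vert Y\Vert$. The period of $E^\varrho(\phi,s)$ is meromorphic in $s$. So it suffices to show that $\Theta f$ has period zero for both kinds of $f$. In both cases we may unfold the integral over $H(\Q)\backslash H(\A)$, by \eqref{eqnsum}.

The orbits of $H(\Q)$ on the Lagrangians $L$ in $\Q^{2n}\oplus\Q^{2n}$ are indexed by the common dimension $j$ of the intersections $L_1$, $L_2$ of $L$ with the two summands.
\begin{itemize}
\item If $0<j<n$, the unipotent radicals of the stabilizers of $L_1$ and $L_2$ preserve $L$. Together they map onto the unipotent radical of the stabilizer of $L_1\oplus L_2$ in $GL(L)$. This orbit contributes zero by cuspidality.
\item If $j=0$, the stabilizer is a copy of $Sp_{2n}$ in $GL(L)$. Cusp forms on $GL_{2n}$ have vanishing periods over $Sp_{2n}$ \cite{JR}.
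\item If $j=n$, the stabilizer is $P\cap H$, whose modulus character is a power of $\vert\det h_1\det h_2\vert$. The inner integral is a period over $M_H$ of a form in $\tau$, and it vanishes by \eqref{eqnFJ} and \eqref{A4}.\qedhere
\end{itemize}
\end{proof}

If $W$ is a cycle of dimension $c-1$ which misses some $U_R$, then Lemmas \ref{lemtempered}, \ref{lemreceding} and \ref{lemperiod} show that $\E$ is integrable over $W$, and that
\begin{equation}
\label{eqnlimit}
\int_W\E=\lim_{t\to\infty}\int_W\eta^{(t)}.
\end{equation}

\subsection{The derivative formula}
\label{subsecformula}

The Hodge bundle is ample on the Satake compactification of $\mc{A}_n$ over $\Z$ \cite[Theorem V.2.3]{FC}. So for some $k>0$ there is a Siegel modular form $\Psi$ of genus $n$, level one and weight $k$, with integral Fourier coefficients and constant term $1$. We regard it as a form in the variable $A_1$, and we represent $\mc{Z}$ by the cycle $\frac{1}{k}\iota_*\dv\Psi$. If $A_1\times A_2$ has totally toric reduction at a valuation, then so does $A_1$, and $\Psi$ does not vanish at $A_1$. Hence this cycle avoids the cusp.

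\begin{proof}[Proof (of Theorem \ref{thmB})]
\textit{Step 1.} Let $\Vert\Psi\Vert^2=\vert\Psi\vert^2(\det Y_1)^k$ and $\varpi=-dd^c\log\det Y_1$. By Lemma \ref{lemtempered},
\begin{equation}
\label{eqnPL}
\int_{\mc{Z}}\eta=\frac{1}{k}\int_\Y\log\Vert\Psi\Vert^2\,dd^c\eta+\int_\Y\varpi\wedge\eta
\end{equation}
for Schwartz forms $\eta$. The form $\varpi$ is $H(\R)$-invariant, so the last term is the integral of a coefficient of $\eta$ over $H(\Z)\backslash H(\R)$. It vanishes for $\eta=\eta^{(t)}$, by Lemma \ref{lemperiod}. Thus \eqref{eqnddceta} and \eqref{eqnlimit} give
\[\int_{\mc{Z}}\E=-\lim_{t\to\infty}\frac{1}{k}\int_\Y\log\Vert\Psi\Vert^2\,\Theta\alpha_t.\]

\textit{Step 2.} We localize this integral at the cusp. The only point above the cusp of $\mc{A}_g$ in the Satake compactification of $\mc{A}_n\times\mc{A}_n$ is the product of the two cusps. So for large $R$, the preimage of $U_R$ in $\Y(\C)$ is the subset
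\[\Y_R=\{\min Y_1>R,\ \min Y_2>R\}\]
of $\Y_P$. By Lemma \ref{lemreceding}, we may replace the integral by $\int_{\Y_R}\log\Vert\Psi\Vert^2\,\alpha_t$ without changing its limit.

On $\Y_R$ the function $\Psi$ is close to $1$, so $\log\Psi$ is holomorphic there, and its Fourier expansion has no constant term. As $\alpha_t$ is invariant, the term $\log\vert\Psi\vert^2$ contributes nothing. The family $\alpha_t$ is receding, so we may then enlarge $\Y_R$ to $\Y_P$. We obtain
\[\int_{\mc{Z}}\E=-\lim_{t\to\infty}\int_{\Y_P}\log\det Y_1\cdot\alpha_t.\]

\textit{Step 3.} We have $\log\det Y_1=\upsilon+\frac{1}{2}\log\det Y$. The second term is constant on each level set of $\det Y$. Integrating first over these level sets, we see that it contributes periods over $M_H$ of forms in $\tau$, which vanish.

For the first term, write $\alpha_t=d\zeta$ with $\zeta=\frac{1}{2\pi i}\partial(\beta^{(t)}\phi_0)$. The form $\zeta$ vanishes for small $\det Y$, and it equals $\varepsilon$ for large $\det Y$. Apply Stokes' theorem on $\{\det Y\leq\varrho\}$ for large $\varrho$. Cusp forms decrease rapidly, so there are no other boundary terms, and
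\[\int_{\Y_P}\upsilon\,\alpha_t=\int_{\det Y=\varrho}\upsilon\,\varepsilon-\int_{\det Y\leq\varrho}d\upsilon\wedge\zeta.\]
The form $d\upsilon$ is $M_H(\R)$-invariant, so the last integral is again made of periods over $M_H$, and it vanishes. The first integral on the right does not depend on $\varrho$, because $\varepsilon_t=\varepsilon$ and the real torus in $\Y_P$ has dimension $c$. We evaluate it at $\varrho=1$ by differentiating \eqref{eqnFJ} and using \eqref{A4}:
\[\int_\Sigma\upsilon\,\varepsilon=L'(1/2,\tau)\,\mc{P}_\infty(1/2,\varphi_\varepsilon).\]
This proves the theorem with $C_\infty=-\mc{P}_\infty(1/2,\varphi_\varepsilon)$, which is nonzero by Proposition \ref{propphi}.
\end{proof}

\section{The reciprocity law}

This section proves Theorem \ref{thmC}, and then deduces Theorem \ref{thmA}.

\subsection{Hecke operators at the cusp}

The algebra $\T$ is spanned by the double cosets $T=\Gamma\gamma\Gamma$ of integral matrices $\gamma\in GSp_{2g}(\Q)^+$. Such a double coset gives a finite \'etale correspondence on $\X$, which sends $(A,x)$ to the pairs $(A',\varphi(x))$, where $\varphi:A\to A'$ runs through the isogenies of type $\gamma$. We let $T$ act on cycles, currents and cohomology by pushforward. The adjoint action on forms is
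\[T^*\eta=\sum_{\gamma'\in\Gamma\backslash\Gamma\gamma\Gamma}\gamma'^*\eta.\]
Consider forms which are invariant under translation in $(u,v)$ and have degree $e$ in these variables. If $\nu$ is the similitude factor of $\gamma$, then passing to dual isogenies shows that $T=\nu^{gr-e}T^*$ on such forms.

Isogenies preserve totally toric reduction. So by the valuative criterion, $\T$ preserves the cycles that avoid the cusp. It also acts on $\varinjlim_R H^*(U_R)=H^*(\X_P)$, compatibly with restriction and with weights.

We may choose the $\gamma'$ in the Siegel parabolic. Then $T^*$ acts on invariant forms through the maps $[\nu]^*$ and the Hecke operators of $GL_g$, by the Satake transform. Suppose that an eigensystem has $[p]^*=x_0$, and that it belongs to a representation $\pi\vert\det\vert^{n+1/2}$ of $GL_g(\A)$. Then its Satake parameters are $(x_0;x_1,\dotsc,x_g)$, where the $x_i$ are those of $\pi_p$. In particular, $T^*$ acts on $\Omega(\tau_{1/2})$ by $\chi(T)$. Hence $T^*\E=\chi(T)\E$, and
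\begin{equation}
\label{eqnhecke}
\int_{TW}\E=\chi(T)\int_W\E.
\end{equation}

\begin{lemma}
\label{lemhecke}
There is a $T_0\in\T\setminus\mf{m}$ which annihilates the part of weight $b+1$ in $H^*(\X_P)$.
\end{lemma}

\begin{proof}
This space is finite dimensional and defined over $\Q$, so it suffices to show that $\chi$ does not occur in it. The cohomology of $\X_P$ is computed by forms which are invariant under $N(\R)\ltimes M_{2g,r}(\R)$. Suppose that $\chi$ occurs in weight $j$. The action of scalar matrices forces $e=gr$, and so $T=T^*$.

By Franke's theorem \cite{franke} for $GL_g$, the eigensystem comes from an automorphic representation $\pi$, which we may take to be isobaric. The multiset $\{x_i^{\pm 1}\}$ depends only on $\chi$. So $\pi\boxplus\pi^\vee$ and $\tau\vert\det\vert^{1/2}\boxplus\tau\vert\det\vert^{-1/2}$ have the same Satake parameters. The classification theorem of Jacquet and Shalika \cite{JS81} then gives $\pi=\tau\vert\det\vert^{\pm 1/2}$.

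The product $x_0^2x_1\dotsb x_g$ also depends only on $\chi$, and it equals $p^{b+c}$. Here $x_0=p^j$ and $x_1\dotsb x_g=p^{\mp n}$. Thus $j=c$ or $j=b$. As $n\geq 2$, neither is $b+1$.
\end{proof}

\subsection{Cycles in the toroidal boundary}

A \textit{$K_1$-chain} on $\X$ will mean a finite sum $\xi=\sum n_i(W_i,f_i)$, where $n_i\in\Q$, the $W_i$ are irreducible subvarieties of dimension $c$ over $\Q$, and $f_i\in\Q(W_i)^\times$. It has a divisor $\dv\xi=\sum n_i\dv f_i$ and a current
\[\Xi=\sum n_i\log\vert f_i\vert^2\,\delta_{W_i},\qquad dd^c\,\Xi=\delta_{\dv\xi}.\]
If $\dv\xi$ avoids the cusp, then $\frac{1}{2\pi i}\partial\Xi$ is closed on $U_R$ for large $R$, and it defines a class $[\xi]\in H^{2b+1}(\X_P)$. The algebra $\T$ acts on $K_1$-chains by pullback and norm, compatibly with all of these constructions.

\begin{proposition}
\label{propunits}
Let $\xi$ be a $K_1$-chain such that $\dv\xi$ avoids the cusp and the component of $[\xi]$ of weight $b+1$ is zero. Let $\omega$ be a closed, invariant, compactly supported form of type $(c,c)$ on $\X_P$. Assume that its class in $H_c^{2c}(\X_P)$ has weight $c$ and maps to zero in $H_c^{2c}(\X(\C))$. Then
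\[\lim_{t\to\infty}\langle\Xi,\Theta\omega_t\rangle=0.\]
\end{proposition}

\begin{proof}
\textit{Step 1.} The classes satisfying the two conditions form a subspace defined over $\Q$. By Lemma \ref{lemhodge} (b), each of them is represented by a form like $\omega$. So by linearity we may assume that the class of $\omega$ is rational, possibly zero. We will show that the limit exists and lies in $\Q\log m$, both for $m=3$ and for $m=4$. This suffices, since $\Q\log 3\cap\Q\log 4=0$.

Compactly supported cohomology commutes with increasing unions. So there is an open $\Gamma'$-stable cone $C_0\subset C$, relatively compact modulo $\Gamma'$ and dilations, with the following property. The form $\omega$ is supported over $C_0$, and it already defines a rational class of weight $c$ in the compactly supported cohomology of the part of $\X_P$ over $C_0$.

\textit{Step 2.} We choose a compactification. Let $F=\Q(\zeta_m)$, which is an imaginary quadratic field, and let $\mc{O}=\mc{O}_F[1/m]$. Let $\X(m)$ be the Kuga scheme with full level $m$ structure over $\mc{O}$. We pull back $\xi$ and $\omega$ to it, and we keep their names. This multiplies the pairing by a positive rational number.

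By \cite[Theorem VI.1.1]{FC} and \cite[Theorem 2.15]{lan}, the scheme $\X(m)$ has a smooth projective toroidal compactification $\overline{\X}$ over $\mc{O}$, whose boundary is a relative normal crossings divisor. Above each zero dimensional cusp it is described by a fan whose support contains $C$. The strata there are split tori over $\mc{O}$, indexed by the orbits of the cones that meet $C$.

After blowing up strata, we may assume that the boundary has simple normal crossings. We may also assume that the fan is so fine that every cone meeting $\overline{C}_0\setminus\{0\}$ has all its rays in $C$. We use three parts of the boundary.
\begin{itemize}
\item Let $D'$ be the union of the boundary divisors which do not lie above a zero dimensional cusp.
\item Let $S$ be the complement of $D'$ in the boundary. It is the union of the strata whose cones have all their rays in $C$.
\item Let $D_0\subset S$ be the union of the strata whose cones meet $\overline{C}_0\setminus\{0\}$. It is closed in $\overline{\X}$.
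\end{itemize}
Both $S$ and $D_0$ are stratified by split tori. For a complex variety of this kind, Totaro \cite[Theorem 3]{totaro} proved that the rational Chow groups inject into Borel--Moore homology. The same then holds over $F$.

\textit{Step 3.} We remove the part of the divisor of $\xi$ that lies in $S$. On $\overline{\X}_F\setminus D'$, the divisor of $\xi$ is $W+W'$, where $W$ comes from the original divisor and $W'$ is a cycle on $S_F$. By the Poincar\'e--Lelong formula, the class of $W'$ in the local cohomology group $H_S^{2b+2}$ is, up to sign, the coboundary of $[\xi]$.

For an integer $k>1$, the map $[k]$ extends to the toric boundary $S$, and it commutes with this coboundary. The Chow groups of $S$ are spanned by closures of strata, and $[k]^*$ multiplies the closure of a stratum of codimension $b+1$ by $k^{b+1}$. So the class of $W'$ comes from the component of $[\xi]$ of weight $b+1$, which is zero.

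By Totaro's theorem, $W'$ is rationally equivalent to zero on $S_F$. We subtract from $\xi$ a $K_1$-chain supported in the boundary, which does not change $\Xi$ on $\X(m)(\C)$. We may thus assume that, on the scheme $\overline{\X}$ over $\mc{O}$,
\begin{equation}
\label{eqndiv}
\dv\xi=\overline{W}+W''+\sum_{\mf{p}\nmid m}W_{\mf{p}}.
\end{equation}
Here $\overline{W}$ is the closure of $W$, the cycle $W''$ is supported on $D'$, and $W_{\mf{p}}$ is a cycle of codimension $b$ in the smooth fiber at $\mf{p}$. Both $\overline{W}$ and $W''$ are disjoint from $D_0$ over $\mc{O}$.

By \cite[Theorem 1.3.5]{GS}, modulo the images of $\partial$ and $\bar\partial$, the current $\Xi$ on $\overline{\X}(\C)$ equals a form $\psi$ of logarithmic type which is smooth away from $\overline{W}$ and $W''$. The form $\psi$ is $dd^c$-closed near $D_0$. Since $\omega_t$ is smooth, closed and of pure type, we have
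\[\langle\Xi,\Theta\omega_t\rangle=\int\psi\wedge\Theta\omega_t.\]

\textit{Step 4.} We find the limit of the forms $\omega_t$. Their supports shrink into every neighborhood of $D_0$ as $t\to\infty$. Take a toric chart attached to a maximal cone which meets $\overline{C}_0\setminus\{0\}$, with coordinates $q_j=e^{2\pi iz_j}$ for $1\leq j\leq b+c$, where now $z_j=x_j+iy_j$. In it,
\[\omega_t=t^{-c}\sum_{\vert I\vert=\vert J\vert=c}a_{IJ}(y/t)\,dz_I\wedge d\bar z_J.\]
The functions $a_{IJ}$ are smooth, with compact support in a conical neighborhood of the cone.

Pair this with a smooth $(b,b)$-form of compact support in the chart. The term $(I,J)$ pairs with a multiple of $dq_{I'}\wedge d\bar q_{J'}$, where primes denote complements. The integrand is $O(t^{-c})$, it is supported where $y=O(t)$, and it decays exponentially in $y_j$ for each $j\in I'\cup J'$. If $I\ne J$, there are more than $b$ such indices, and the integral is $O(1/t)$.

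If $I=J$, we substitute $ty_j$ for $y_j$ when $j\in I$, and apply dominated convergence. The limit is a constant times the integral of the test form over $\{q_j=0\textrm{ for }j\in I\}$. Up to a universal factor, the constant is the integral of $a_{II}$ over the face spanned by $I$. Therefore $\Theta\omega_t$ converges to the current of integration over a cycle
\[B=\sum_\sigma a_\sigma V_\sigma,\qquad a_\sigma\in\C,\]
where the $V_\sigma\subset D_0$ are closures of strata of dimension $b$. In particular,
\[\lim_{t\to\infty}\langle\Xi,\Theta\omega_t\rangle=\int_B\psi.\]

Choose a neighborhood of $D_0(\C)$ that retracts onto it. By Step 1, the class of $\Theta\omega_t$ in the homology of this neighborhood is rational, and it is independent of $t$ for large $t$. So $B$ is homologous on $D_0$ to a combination of the $V_\sigma$ with rational coefficients. By Totaro's theorem, the two combinations are rationally equivalent on $D_0$. As $\psi$ is $dd^c$-closed there, it has the same integral over both. So we may assume that $a_\sigma\in\Q$. By the hypothesis on $\omega$, the cycle $B$ is homologically trivial on $\overline{\X}(\C)$.

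\textit{Step 5.} We apply the product formula. The pair $(\dv\xi,-\psi)$ is zero in the arithmetic Chow group of $\overline{\X}$. Each $V_\sigma$ is smooth and projective over $\mc{O}$. Pull the pair back to $V_\sigma$, push it forward to $\mc{O}$, and take its arithmetic degree \cite[Theorems 4.4.3 and 3.6.1]{GS}. This degree is well defined in $\R/\Q\log m$.

The first two terms of \eqref{eqndiv} are disjoint from $V_\sigma$. The two complex embeddings of $F$ are conjugate, so they contribute equally. We obtain
\[\int_{V_\sigma(\C)}\psi\equiv\sum_{\mf{p}\nmid m}\deg(W_{\mf{p}}\cdot V_{\sigma,\mf{p}})\,\log\#(\mc{O}/\mf{p})\pmod{\Q\log m}.\]
Multiply by $a_\sigma$ and sum over $\sigma$. By smooth and proper base change, the reduction $B_{\mf{p}}$ is homologically trivial, and so $\deg(W_{\mf{p}}\cdot B_{\mf{p}})=0$ for every $\mf{p}\nmid m$. Hence $\int_B\psi\in\Q\log m$, as required.
\end{proof}

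\begin{proof}[Proof (of Theorem \ref{thmC})]
Write $W=\dv\xi$. By \eqref{eqnhecke} and Lemma \ref{lemhecke}, we may replace $\xi$ by $T_0\xi$. So we assume that the component of $[\xi]$ of weight $b+1$ is zero. By \eqref{eqnlimit}, Lemma \ref{lemtempered} and \eqref{eqnddceta},
\[\int_W\E=\lim_{t\to\infty}\langle\Xi,dd^c\eta^{(t)}\rangle=-\lim_{t\to\infty}\langle\Xi,\Theta\alpha_t\rangle.\]

By \eqref{eqnborel} and Lemma \ref{lemhodge} (d), we can write $\alpha=\omega+dd^c\kappa$. Here $\omega\in\Omega(\mc{F}_0)$ is closed of type $(c,c)$, and $\kappa\in\Omega(\mc{F}_1)$. Lemmas \ref{lemtempered} and \ref{lemreceding} give
\[\langle\Xi,\Theta\,dd^c\kappa_t\rangle=\int_W\Theta\kappa_t\longrightarrow 0.\]

It remains to check that Proposition \ref{propunits} applies to $\omega$. The difference
\[\alpha_t-\alpha=dd^c\bigl((\beta^{(t)}-\beta^{(1)})\phi_0\bigr)\]
is exact in $\Omega(\mc{F}_1)$. So by \eqref{eqnborel}, the forms $\omega_t$ and $\omega$ have the same class in $H_c^{2c}(\X_P)$, which means that this class has weight $c$. Moreover,
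\[\Theta\omega=-dd^c(\eta^{(1)}+\Theta\kappa)\]
is the differential of a Schwartz form. By Borel's theorem, its class in $H_c^{2c}(\X(\C))$ is zero. So the proposition applies, and $\int_W\E=0$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof (of Theorem \ref{thmA})]
We begin with (b). Suppose that $\mc{Z}$ is zero in $\CH^{b+1}(\X)_{\mf{m}}$. Then $T\mc{Z}$ is rationally equivalent to zero for some $T$ with $\chi(T)\ne 0$. This cycle avoids the cusp. So Theorem \ref{thmC}, equation \eqref{eqnhecke} and Theorem \ref{thmB} give
\[0=\int_{T\mc{Z}}\E=\chi(T)\,C_\infty\,L'(1/2,\tau).\]
Hence $L'(1/2,\tau)=0$.

For (a), it suffices to show that the component $[\mc{Z}]_\chi$ of the class of $\mc{Z}$ in the generalized $\chi$-eigenspace of $H^*(\X(\C),\C)$ is zero. As in Lemma \ref{lemhecke}, this eigenspace lies in the cohomology of $\Gamma$ with coefficients in the constant forms of degree $gr$. By Franke and Schwermer \cite{franke,FS}, that cohomology is the direct sum of pieces indexed by cuspidal supports.

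Every cuspidal representation of a symplectic group has a weak transfer to a general linear group \cite{CFK}, and the transfer attached to $\chi$ is
\[\tau\vert\det\vert^{1/2}\boxplus 1\boxplus\tau\vert\det\vert^{-1/2}.\]
So by \cite{JS81}, the only proper cuspidal support that can contribute is $(P,\tau\vert\det\vert^{1/2})$.

The Eisenstein series with this support are holomorphic at $s=1/2$. So the corresponding space of automorphic forms consists of their values and derivatives. The part of the constant term with exponent $1/2$ identifies this space with the representation induced from $\tau_{1/2}[\log]$. The spaces $\tau_{\pm 1/2}[\log]$ are distinct direct summands of the space of automorphic forms on $GL_g$. By Franke's theorem for $GL_g$, it follows that this piece of the cohomology injects into $H^*(\X_P)$ under restriction to $U_R$.

Cuspidal classes restrict to zero on $U_R$. So does $[\mc{Z}]_\chi$, because $\mc{Z}$ avoids the cusp. Therefore $[\mc{Z}]_\chi$ is cuspidal.

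Poincar\'e duality is a perfect pairing on cuspidal cohomology, and $T$ and $T^*$ are adjoint for it. So we need only show that $\int_{\mc{Z}}\eta=0$ for every cuspidal harmonic form $\eta$ of type $(c-1,c-1)$. Formula \eqref{eqnPL} holds for such forms with any coefficient system, and it shows that this integral is the period of a cusp form on $Sp_{4n}$ over $Sp_{2n}\times Sp_{2n}$. All such periods vanish, by a theorem of Ash, Ginzburg and Rallis \cite{AGR}. This proves (a).

For the last assertion, use (a) to choose $T\notin\mf{m}$ such that $T\mc{Z}$ is homologically trivial. By (b), the cycle $T\mc{Z}$ is nonzero in $\CH^{b+1}(\X)$.
\end{proof}

\subsection{Examples}

The root number of $\tau$ is the product of the numbers $i^{w_j+1}$ for $1\leq j\leq n$. When it is $-1$, assumption \eqref{A4} holds automatically.

\begin{example}
Let $f$ be a cuspidal eigenform of level one and weight $k$, and let $n\geq 2$. By Newton and Thorne \cite{NT}, all symmetric powers of $f$ are cuspidal automorphic. The representation $\tau=\Sym^{2n-1}f$ is of symplectic type, and
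\[w_i=(2n+1-2i)(k-1).\]
So \eqref{A1}--\eqref{A3} hold. Thus a simple central zero of $L(s,\Sym^{2n-1}f)$ always gives rise to a cycle of infinite order.

For the symmetric cube, the root number is $-1$ for every $f$, and the only hypothesis left is $L'(1/2,\Sym^3f)\ne 0$. For Ramanujan's form of weight $12$ we may take $r=13$. The cycle $\mc{Z}$ then has codimension $31$ in the $13$-fold fiber power of the universal abelian fourfold.
\end{example}

\begin{example}
Consider a cuspidal Siegel eigenform of genus two, level one and weight $\det^k\otimes\Sym^j$, with $j\geq 2$ even and $k\geq 5$ odd. By Arthur's classification, its spinor $L$-function is that of a cuspidal representation $\tau$ of $GL_4(\A)$ of symplectic type; see \cite[Section 9.1]{CL}. We have $w_1=j+2k-3$ and $w_2=j+1$, and the root number is $-1$. So \eqref{A1}--\eqref{A4} hold. Whenever the central derivative of the spinor $L$-function is nonzero, Theorem \ref{thmA} produces a homologically trivial cycle of infinite order on a Kuga variety over $\mc{A}_4$.
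\end{example}

\end{document}
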